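\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\fy}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\LR}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
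\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Global dynamics at large energy for generic NLKG]{Global dynamics at large energy\\ for generic nonlinear Klein-Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L71, 35B40, 35B44}
\keywords{nonlinear Klein-Gordon equation, generic dynamics, scattering, blow-up, center-stable set, Morse index}

\begin{abstract}
For a Baire generic nonlinearity in three space dimensions, we prove that the initial data which scatter or blow up form an open dense set. The other data lie on countably many Lipschitz hypersurfaces, and outside a set of codimension two their solutions approach a single soliton with one unstable direction. For generic perturbations of the focusing cubic equation this holds for radial data of any energy, and without symmetry below twice the ground state energy. If the potential has a barrier on only one side of the vacuum, it holds for all data in the energy space.
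\end{abstract}

\maketitle

\section{Introduction}

We study real solutions of the nonlinear Klein-Gordon equation
\begin{equation}\label{NLKG}
 \Box u+u=f(u),\qquad \Box=\p_t^2-\Delta,\qquad (t,x)\in\R^{1+3},
\end{equation}
where $f(0)=0$ and $|f'(s)|\lec s^2$. The model is the focusing cubic case $f(s)=s^3$. The equation is locally wellposed for $\vec u=(u,u_t)\in\HH:=H^1\times L^2$. With $F(s)=\int_0^sf$, it conserves
\[
 E=\int\Bigl[\frac{u_t^2+|\na u|^2+u^2}{2}-F(u)\Bigr]dx,\qquad P=-\int u_t\na u\,dx.
\]
A solution \emph{scatters} if it approaches a free wave in $\HH$ as $t\to\I$, and \emph{blows up} if its forward lifespan is finite. A \emph{soliton} is a nonzero $H^1$ solution of $-\Delta Q+Q=f(Q)$. A \emph{traveling wave} with profile $Q$ is a translated Lorentz transform of $Q$. We write $J(\fy)=E(\fy,0)$, and define the ground state energy by
\[
 m:=\inf\Bigl\{J(\fy)\ \Big|\ \fy\ne0,\ \|\fy\|_{H^1}^2=\int\fy f(\fy)\,dx\Bigr\}.
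\]

For the cubic equation, every solution with $E<m$ scatters or blows up, by Payne, Sattinger \cite{PS} and Ibrahim, Masmoudi, Nakanishi \cite{IMN}. Nakanishi and Schlag \cite{NS1,NS2} classified the solutions with energy at most slightly above $m$. The only new behavior there is convergence to the ground state, and it takes place on a hypersurface. See \cite{GK} for recent quantitative work near this threshold. At higher energy there are multi-solitons \cite{CM}, and Chen and Jendrej \cite{CJ} proved conditional asymptotic stability of well-separated ones.

The natural question is whether the picture of \cite{NS1,NS2} persists away from the ground state. Does a typical solution still scatter or blow up? Is the transition between the two still governed by a single soliton? These questions were explored numerically in \cite{DS}. A description of this kind at all energies was obtained by Jia, Liu, Schlag and Xu \cite{JLSX} for the radial defocusing critical wave equation with a potential. It rests on soliton resolution, for which there are methods in the massless case \cite{DKM,DJKM} and in the damped case \cite{BRS,CMY}. For \eqref{NLKG} the obstacle is the possibility of localized oscillating solutions, such as breathers. They are expected to be absent for generic equations; see Komech's conjecture \cite{Kom}, and \cite{BMW,GGSZ} in one dimension.

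We answer both questions for generic $f$, in three settings. Fix a smooth $f_0$ with $f_0(0)=0$ and $|f_0'(s)|\lec s^2$. For $5\le k\le\I$, let $\F^k$ consist of all $f_0+g$ with
\[
 g\in C^k(\R),\qquad g(0)=0,\qquad \sup_{s\ne0}|g'(s)|/\min(s^2,1)<\I .
\]
This norm and the topology of $C^k_{\rm loc}$ make $\F^k$ a complete metric space. We put $\F=\F^\I$, and consider the open subset given by the focusing condition
\begin{equation}\label{focus}
 sf(s)\ge\nu F(s)-cs^2\quad(s\in\R)\qquad\text{for some }\nu>2,\ 0\le c<\nu/2-1.
\end{equation}
It implies $m>0$. The phase space $\X$ will be one of the following:
\begin{enumerate}
\item[(A)] the radial data in $\HH$;
\item[(B)] the data in $\HH$ with $E^2-|P|^2<(2m)^2$;
\item[(C)] the whole of $\HH$, provided that $f(s)>s$ for all $s<0$.
\end{enumerate}
Cases (A) and (B) apply in a neighborhood of $f_0=s^3$. Case (C) applies, for example, in a neighborhood of $f_0=s^3\theta(s/\e)$, where $\e>0$ is small and $\theta$ is a smooth cutoff with $\theta=1$ on $[-1,\I)$ and $\theta=0$ on $(-\I,-2]$.

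We say that a subset of a Hilbert space has \emph{codimension at least $k$} if it is a countable union of sets $A$, each of which admits a $k$-dimensional subspace $\mathcal U$ and $c>0$ with
\begin{equation}\label{graph}
 \operatorname{dist}(a-b,\mathcal U)\ge c\|a-b\|\qquad(a,b\in A).
\end{equation}
Thus $A$ is a Lipschitz graph over a subset of $\mathcal U^\perp$, and it is nowhere dense if $k\ge1$. In case (A) the ambient space is that of radial data.

\begin{thm}\label{thm1}
There is a residual set $\mathcal R\subset\F$ with the following property. Let $f\in\mathcal R$ satisfy \eqref{focus}, and let $\X$ be as in {\rm(A)}, {\rm(B)} or {\rm(C)}. Then the set $\Sc$ of scattering data and the set $\B$ of blow-up data are open in $\X$, and their union is dense. The trapped set $\T=\X\setminus(\Sc\cup\B)$ has codimension at least one.
\end{thm}

Applying this in both time directions, we obtain the nine classes of \cite{NS2}. The four without trapping are open, and together they are dense.

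To describe $\T$ we use the norm
\[
 |(\fy_0,\fy_1)|_w:=\|\fy_0\|_{L^4}+\|(1-\Delta)^{-1/2}\fy_1\|_{L^4},
\]
in which free waves tend to zero. Let $\vec Q_\ell$ be the data of the Lorentz transform of $Q$ with velocity $\ell$. The \emph{index} of $Q$ is the number of negative eigenvalues of $L_Q=-\Delta+1-f'(Q)$, counted with multiplicity, and on radial functions in case (A). It is positive, because $\LR{L_Q(x\cdot\na Q),x\cdot\na Q}=-\|\na Q\|_2^2$.

\begin{thm}\label{thm2}
In the setting of Theorem \ref{thm1}, let $\vec u(0)\in\T$. Then $u$ is bounded in $\HH$ for $t\ge0$, and there are $N\ge1$, radial solitons $Q^1,\dots,Q^N$, and paths $x_j(t)$, $\ell_j(t)$ with $\sup|\ell_j|<1$, such that as $t\to\I$,
\begin{equation}\label{resol}
 \Bigl|\vec u(t)-\sum_{j=1}^N\vec Q^j_{\ell_j(t)}(\cdot-x_j(t))\Bigr|_w\to0,\qquad |x_i(t)-x_j(t)|\to\I\quad(i\ne j).
\end{equation}
In cases {\rm(A)} and {\rm(B)} we have $N=1$. For every $k\ge1$, the data for which the indices of the $Q^j$ add up to $k$ or more form a set of codimension at least $k$.

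In particular, outside a set of codimension at least two, every trapped solution approaches a single soliton of index one.
\end{thm}

Near the cubic nonlinearity we have $s^2f'(s)>sf(s)$ for $s\ne0$. Testing $L_Q$ on the positive and negative parts of $Q$ then shows that a soliton of index one does not change sign.

Several things are not proved here. We do not know whether $s^3$ itself belongs to $\mathcal R$. Outside (C) we do not treat nonradial data beyond the bound in (B), since we do not exclude elastic collisions of solitons or a drift along families of nonradial solitons. In \eqref{resol} we claim neither that the velocities converge nor that the remainder scatters in $\HH$. Finally, we cover $\T$ by Lipschitz graphs, but do not show that it is a manifold.

The proof has two parts. Sections \ref{s:lim}--\ref{s:dyn} lead to \eqref{resol}. As in Tao's work on the Schr\"odinger equation \cite{Tao1,Tao2}, the late-time limits of a bounded solution satisfy both the retarded and the advanced Duhamel formula. For generic $f$ this forces $|U_t|\le|\na U|$, and that inequality gives a Liouville theorem. In Section \ref{s:cs} we compare two trapped solutions directly, by an invariant cone argument in the spirit of Bates and Jones \cite{BJ}. It needs no modulation equations, no dispersive estimate for $L_Q$, and no smallness of the radiation in $\HH$. The inequality $|U_t|\le|\na U|$ is the most technical step, and its proof is deferred to Section \ref{s:level}.

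\section{Limit solutions}\label{s:lim}

In this section $f\in\F^k$, and all solutions are bounded by $M$ in $\HH$. Constants may depend on $M$, and are uniform along convergent sequences in $\F^k$. Weak limits of such solutions are solutions, and the limit is determined by the weak limit of the data. We write $X=(t,x)$ and $r=|x|$. The retarded and advanced fundamental solutions of $\Box+1$ are
\begin{equation}\label{kernel}
 K_\pm=K^0_\pm-1_{\{\pm t>r\}}\frac{J_1(\sqrt{t^2-r^2})}{4\pi\sqrt{t^2-r^2}},\qquad K^0_\pm=\frac{\de(t\mp r)}{4\pi r},
\end{equation}
where the Bessel function satisfies $|J_1(s)/s|\lec\LR{s}^{-3/2}$.

Let $\Omega(u,\psi)(t)=\int(u_t\psi-u\psi_t)\,dx$. We denote by $\NN_M(f)$ the set of solutions $U$ on $\R^{1+3}$, bounded by $M$, such that $\Omega(U,\psi)(t)\to0$ as $t\to\pm\I$ for every free wave $\psi$ with Schwartz data. By Duhamel's formula,
\begin{equation}\label{retadv}
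 U=K_+*f(U)=K_-*f(U)\qquad(U\in\NN_M(f)).
\end{equation}
A \emph{limit solution} of a forward global $u$ is a weak limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\I$.

\begin{lem}\label{l:limit}
Every limit solution belongs to $\NN_M(f)$. If $f_n\to f$ and $U_n\in\NN_M(f_n)$, then every weak limit of $U_n$ belongs to $\NN_M(f)$.
\end{lem}
\begin{proof}
Since $f(u)$ is bounded in $L^1_x$, we have $\p_t\Omega(u,\psi)=\int f(u)\psi\,dx=O(\LR{t}^{-3/2})$. Hence $\NN_M(f)$ is characterized by the closed condition $|\Omega(U,\psi)(t)|\le C_\psi\LR{t}^{-1/2}$, which gives the second claim.

The same bound gives a free wave $u_+$ of finite energy with $\Omega(u,\psi)(\I)=\Omega(u_+,\psi)$ for all $\psi$. The data of $\psi_n=\psi(\cdot-t_n,\cdot-x_n)$ tend weakly to zero, so $\Omega(u,\psi_n)$ tends to zero both at time $0$ and at time $\I$. Integrating from these two times, we get $|\Omega(u,\psi_n)(t_n+t)|\le C_\psi\LR{t}^{-1/2}+o(1)$.
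\end{proof}

We will use the local conservation laws $\p_te+\na\cdot p=0$ and $\p_tp_i+\p_jT_{ij}=0$, where $e$ is the energy density, $p=-U_t\na U$, and $T_{ij}=U_iU_j+\de_{ij}(U_t^2-e)$.

A \emph{shell} is a set $\{(t_0\pm|y|,x_0+y)\mid y\in A\}$ with the measure $dy$, where $A=\{|y|\le2\}$ or $A=\{T\le|y|\le2T\}$, $T\ge1$. Let $\|G\|_{Y^a}$ be the essential supremum of the $L^a$ norms of $G$ on shells. Foliating by shells, we have
\begin{equation}\label{slab}
 \int_{\LR{X}\simeq T,\ ||t|-r|\le h}|G|\,dX\lec h\|G\|_{Y^1}\qquad(0<h\lec T).
\end{equation}

\begin{lem}[Flux bound]\label{l:flux}
If $U\in\NN_M(f)$, then $\|U\|_{Y^2}+\|U\|_{Y^6}\lec1$.
\end{lem}
\begin{proof}
By symmetry it suffices to bound $V(y)=U(|y|,y)$ in $H^1(A)$. The flux identity for the free energy, with $f(U)\in L^\I_tL^2_x$, bounds $V$ in $H^1$ on each annulus of unit width. So we may assume that $T$ is large. The flux identity for $e$ gives
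\begin{equation}\label{flux}
 \|V\|_{H^1(A)}^2\lec1+\int_AV^4\,dy .
\end{equation}
Let $D=\p_t+\p_r$. For any function $\phi(t-r)$,
\[
 \frac{d}{dt}\int\phi\,(e-p_r)\,dx=\int\phi'(DU)^2dx-\int\frac{\phi}{r}(T_{ii}-T_{rr})\,dx.
\]
Take $\phi$ nondecreasing with $|\phi|\lec R$, $\phi'=1$ on $[-2R,2R]$, and $\phi=0$ on $[3R,\I)$. Then
\begin{equation}\label{nullen}
 \int_{T/2}^{3T}\int_{|t-r|\le2R}(DU)^2\,dx\,dt\lec R\qquad(T\gg R).
\end{equation}

We claim that for each $\de>0$ there is $R$ such that
\[
 |x_0|\ge R^2,\quad \|U\|_{L^2(B(X_0,4))}\ge\de\quad\Longrightarrow\quad\|DU\|_{L^2(B(X_0,R))}\ge1/R.
\]
Otherwise, after a rotation, a weak limit is a nonzero solution $W(x_1-t,x')$ with $W\in H^1(\R^3)$. For almost every $x_1$ it solves $-\Delta_{x'}W+W=f(W)$ in $\R^2$. By the Gagliardo-Nirenberg inequality, $\|W(x_1,\cdot)\|_{L^2}$ is then either zero or bounded below. This norm is continuous in $x_1$ and tends to zero at infinity, so $W=0$, a contradiction.

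Now cover $A$ by unit cubes. Those meeting $\p A$ contribute $O(1)$ to $\int V^4$ in total. By the claim and \eqref{nullen}, only $O_\de(1)$ cubes correspond to a point $X_0$ of the cone with $\|U\|_{L^2(B(X_0,4))}\ge\de$, and each contributes $O(1)$. On any other cube the trace inequality gives $\|V\|_2\lec\de^{1/2}$. Hence $\|V\|_3\lec\de^{1/4}$ and $\|V\|_4^4\le\|V\|_3^2\|V\|_6^2\lec\de^{1/2}\|V\|_{H^1}^2$ on that cube. For small $\de$ these terms are absorbed in \eqref{flux}.
\end{proof}

Let $\|G\|_Z$ be the essential supremum of the $L^2$ norms of $G$ on intersections of light cones with unit balls. Let $K=K_\pm$, and let $K^T$ be its smooth truncation to $|t|\lec T$, where $T\ge1$. By \eqref{kernel} and \eqref{slab}, the part $|t|\simeq T$ of $|K|*|G|$ is at most a constant times $(T^{-1}+\int_0^T\LR{Th}^{-3/4}dh)\|G\|_{Y^1}$. Since also $1/r\in L^2_{\rm loc}(\R^3)$, we obtain
\begin{equation}\label{nearfar}
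 |K-K^T|*|G|\lec T^{-1/2}\|G\|_{Y^1},\qquad |K^T|*|G|\lec T^C\|G\|_Z .
\end{equation}
The combination of flux bounds with Kirchhoff's formula goes back to J\"orgens \cite{Jor}.

\begin{lem}[Regularity]\label{l:reg}
The derivatives of $U\in\NN_M(f)$ of each order up to $k-2$ are uniformly bounded.
\end{lem}
\begin{proof}
We may assume $k<\I$. Lemma \ref{l:flux}, \eqref{retadv} and \eqref{nearfar} give $U\in L^\I$. Let $\Delta_j$, $j\ge0$, be the Littlewood-Paley projections on $\R^4$. Following Meyer \cite{Mey}, write
\begin{equation}\label{meyer}
 f(U)=\sum_jm_j\Delta_jU,\qquad m_j=\int_0^1f'\Bigl(\sum_{i<j}\Delta_iU+\sigma\Delta_jU\Bigr)d\sigma .
\end{equation}
As $f'$ vanishes to second order and $U\in Y^2\cap L^\I$, we have $\|\p^am_j\|_{Y^1\cap L^\I}\lec2^{j|a|}$ for $|a|\le k-1$. Hence for $0<s<k-1$,
\begin{equation}\label{tame}
\begin{split}
 \sup_j2^{js}\|\Delta_jf(U)\|_{Y^1\cap L^\I}&\lec\sup_j2^{js}\|\Delta_jU\|_\I,\\
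 \sup_j2^{js}\|\Delta_jf(U)\|_Z&\lec\sup_j2^{js}\|\Delta_jU\|_Z .
\end{split}
\end{equation}
The energy estimate bounds $K^T*G$ in $H^1$ of any unit ball by $T^C\|G\|_\I$. With the trace inequality and \eqref{nearfar}, this yields
\begin{align*}
 \|\Delta_jU\|_Z&\lec(T^{-1/2}+T^C2^{-j/2})\|\Delta_jf(U)\|_{Y^1\cap L^\I},\\
 \|\Delta_jU\|_\I&\lec T^{-1/2}\|\Delta_jf(U)\|_{Y^1}+T^C\|\Delta_jf(U)\|_Z .
\end{align*}
Suppose that $\|\Delta_jf(U)\|_{Y^1\cap L^\I}\lec2^{-js}$, which is true for $s=0$. In each line take $T$ to be a small power of $2^j$. The first line and \eqref{tame} give $\|\Delta_jf(U)\|_Z\lec2^{-j(s+\ga)}$. The second then gives $\|\Delta_jU\|_\I\lec2^{-j(s+\ga')}$, with fixed $0<\ga'<\ga<1/2$. By \eqref{tame} we can iterate until $s>k-2$.
\end{proof}

\begin{lem}[Confinement]\label{l:conf}
There is $\de_0>0$ such that $\|U\|_\I>\de_0$ for all nonzero $U\in\NN_M(f)$. For each such $U$ and each $c>0$, there are $R>0$ and $0<b<1$ with
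\[
 \{|U|\ge c\}\subset\{|x|\le R+b|t|\}.
\]
\end{lem}
\begin{proof}
Let $D$ be a set containing the causal past of each of its points, and suppose $|U|\le\de_0$ on $D$. By \eqref{nearfar}, $\sup_D|U|\lec(T^{-1/2}+T^C\de_0^2)\sup_D|U|$. So $U=0$ on $D$ if $\de_0$ is small.

Next, every point where $|U|\ge c$ has in its causal past a point where $|U|\ge\de_0$, at a time lag between $1$ and some $C(c)$. Otherwise a limit of translates would satisfy $|U(0)|\ge c$, and $|U|\le\de_0$ on $\{t\le-\max(1,r)\}$. It would vanish there, and so at the origin by finite speed of propagation.

Starting from $(t,x)$ with $|U|\ge c$ and $t$ large, we thus get a causal chain of points where $|U|\ge\de_0$, going backward with bounded steps. Its first point with negative time lies in a fixed compact set. Along the chain $t'-|x'|$ therefore stays between $-C$ and $t-|x|$. There are $\gec t$ points of the chain with $t'\ge t/2$, and $\int U^2\gec1$ near each. Now \eqref{slab} gives $t\lec t-|x|+C$. Negative times are symmetric.
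\end{proof}

\section{Rigidity}\label{s:rig}

For a function $U$ we write $q=|\na U|^2-U_t^2$. The set $\mathcal R$ is the intersection of the residual sets in the next two statements.

\begin{prop}\label{p:level}
For $f$ in a residual subset of $\F$, we have $q\ge0$ for every $M$ and every $U\in\NN_M(f)$.
\end{prop}

This is proved in Section \ref{s:level}.

\begin{lem}\label{l:rational}
For $f$ in a residual subset of $\F$, no radial soliton has a rational value $Q(0)$.
\end{lem}
\begin{proof}
For rational $a\ne0$ and an integer $M$, the set of $f$ having a radial soliton with $Q(0)=a$ and $\|Q\|_{H^1}\le M$ is closed. Suppose that $f$ is an interior point.

Since $Q_r^2/2+F(Q)-Q^2/2$ is strictly decreasing, $Q$ takes values near $a$ only for small $r$, where it is strictly monotone. Let $\chi\ne0$ be the radial solution of $L_Q\chi=0$ on $r>0$ which decays at infinity. We can then choose $g\in C_c^\I(\R\setminus\{0,a\})$ with $\int g(Q)\chi\,dx\ne0$.

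Let $Q_\e$ be the soliton of $f+\e g$ with $Q_\e(0)=a$. These decay uniformly, by the radial Sobolev inequality. Thus $(Q_\e-Q)/\e$ converges to a solution of $L_Qw=g(Q)$ which vanishes near $r=0$ and, by the maximum principle, decays exponentially. Pairing with $\chi$ gives a contradiction.
\end{proof}

From now on $f$ is smooth. The condition $q\ge0$ has two consequences for a solution $U$ bounded in $C^{1,1}$. First,
\begin{equation}\label{persist}
 \max_{|x'-x|\le|t'-t|}|U(t',x')|\ge|U(t,x)|\qquad(t'\in\R).
\end{equation}
Indeed, at a maximum point either $dU=0$, or $\na|U|$ points out of the ball. In both cases $|U_t|\le|\na U|$ shows that the maximum does not decrease with $|t'-t|$. Secondly, $\Box\Phi(U)=\Phi'(U)\Box U-\Phi''(U)q\le\Phi'(U)\Box U$ for convex $\Phi$. So we have an analogue of Kato's inequality,
\begin{equation}\label{kato}
 (\Box+1)|U|\le|f(U)| .
\end{equation}
Fix $\de_1>0$ such that $|f(s)|\le|s|/4$ for $|s|\le\de_1$.

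\begin{prop}[Liouville theorem]\label{p:liou}
Let $U\ne0$ be a solution on $\R^{1+3}$, bounded in $\HH$ and in $C^{1,1}$, with $q\ge0$. Suppose that the sets $\{|U(t)|\ge\de_1\}$ have uniformly bounded diameter. Then $U$ is a traveling wave.
\end{prop}
\begin{proof}
\emph{Step 1: a rest frame.} For small $\ga>0$, the function $\psi=e^{-\ga\LR{X-X_0}}$ satisfies $(\Box+1)\psi\ge\psi/2$. Testing \eqref{kato} with it gives $\int|U|\psi\lec\int_{|U|\ge\de_1}\psi$. By this and \eqref{persist}, we can choose $x(t)\in\{|U(t)|\ge\de_1\}$ for every $t$, and $|x(t)-x(s)|\le|t-s|+C$. By interpolation, $U$ and $dU$ decay exponentially in $|x-x(t)|$. Since free waves decay in $L^\I$, it follows that $U\in\NN_M(f)$ for some $M$. So Lemmas \ref{l:reg} and \ref{l:conf} apply.

Let $\phi$ increase strictly from $0$ to $1$, and integrate over $t\in\R$ the identity
\[
 \frac{d}{dt}\int\phi(t\mp x_1)(e\mp p_1)\,dx=\int\phi'(t\mp x_1)(U_t\pm U_{x_1})^2dx .
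\]
By Lemma \ref{l:conf} we get $E\mp P_1>0$, so $E>0$. Since $\p_t\int xe\,dx=P$, we have $x(t)=tP/E+O(1)$, and Lemma \ref{l:conf} gives $|P|<E$. After a Lorentz transform we may assume that $U$ decays exponentially in $|x|$, uniformly in $t$. We must show that $U_t=0$.

\emph{Step 2: the decay rate of a soliton.} Say that a function has \emph{rate} $b$ if each of its derivatives is $O(e^{-b'|x|})$ for all $b'<b$, uniformly in $t$. Let $b<1$ and $\psi=\exp(b\varrho(x)-\e\LR{t-t_0})$, where $\varrho$ is bounded, $|\na\varrho|\le1$ and $|\Delta\varrho|\le\e$. Then $(\Box+1)\psi\ge(1-b^2-C\e)\psi$. So \eqref{kato} bounds $\int|U|\psi$ by the integral of $\psi$ over a fixed cylinder $|x|\le R$. Letting $\varrho$ increase to $|x|+O(1)$ and interpolating, we see that $U$ has rate $1$.

\emph{Step 3: $U_t$ has every rate.} This is in the spirit of the Froese-Herbst theorem \cite{FH}. Suppose that $U_t$ has rate $b\ge1$. Then $(\Box+1)U_t=f'(U)U_t$ has rate $b+2$. Let $v$ and $G$ be obtained from $U_t$ and $f'(U)U_t$ by smoothly removing the time frequencies $|\tau|\lec\e$. They have the same rates, uniformly in $\e$, and $v\to U_t$ as $\e\to0$ because $U$ is bounded. The Fourier transform in $(t,x_2,x_3)$ gives
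\[
 (-\p_{x_1}^2+\mu)\hat v=\hat G,\qquad\mu=1+|\xi'|^2-\tau^2 .
\]
Consider the fundamental solutions
\[
 k_0(s)=1_{\{s<0\}}\frac{\sinh(\sqrt\mu\,s)}{\sqrt\mu}\quad(\mu\in\R),\qquad k_1(s)=\frac{e^{-\sqrt\mu|s|}}{2\sqrt\mu}\quad(\mu>0).
\]
The decay of $v$ gives $\hat v=k_1*\hat G$ on $\{\mu>0\}$, and $\hat v=k_0*\hat G$ on $\{\mu<1\}$. On $\{0<\mu<(b+2)^2\}$,
\[
 (k_1-k_0)*\hat G=\frac{e^{-\sqrt\mu\,x_1}}{2\sqrt\mu}A,\qquad A=\int e^{\sqrt\mu\,y}\hat G(\tau,y,\xi')\,dy .
\]
Here $A$ is a distribution in $\tau$, real analytic in $\xi'$, and it vanishes where $\mu<1$. For $\tau\ne0$, the range of $\xi'\in\R^2$ is a disc or an annulus which meets $\{\mu<1\}$. Near $\tau=0$ we have $\hat G=0$. Hence $A=0$.

We may therefore write $\hat v=k*\hat G$, where $k$ passes smoothly from $k_0$ to $k_1$ as $\sqrt\mu$ goes from $b+1$ to $b+3/2$. Then $|k|+|\p_\mu k|$ is $O(\LR{s}^3e^{-(b+1)s})$ for $s>0$, and $O(\LR{s}^3e^{(b+3/2)|s|})$ for $s<0$. These bounds control $k$ as a multiplier on $L^2(\LR{t}^{-2}dt\,dx')$, with the loss of one time derivative. So $v$ decays in that norm like $e^{-b'x_1}$ as $x_1\to+\I$, for all $b'<b+1$ and uniformly in $\e$. Time translations, rotations and interpolation show that $U_t$ has rate $b+1$.

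\emph{Step 4: unique continuation.} Let $v=\theta(t/T)U_t$, with $\theta\in C_c^\I$ and $\theta(0)=1$. For $b\ge1$, use $k=k_0$ where $\mu<b^2$, and $k=k_1$ elsewhere. Then $e^{bs}|k(s)|\le1/(2b)$. Since $f'(U)\in L^1_{x_1}L^\I_{t,x'}$, Plancherel's theorem gives
\[
 \|e^{bx_1}v\|_{L^\I_{x_1}L^2}\le\frac1{2b}\|e^{bx_1}(\Box+1)v\|_{L^1_{x_1}L^2}\le\frac Cb\|e^{bx_1}v\|_{L^\I_{x_1}L^2}+C_bT^{-1/2}.
\]
Taking $b>2C$ and $T\to\I$, we conclude that $U_t=0$.
\end{proof}

\begin{cor}\label{c:onesided}
Suppose that $f(s)>s$ for $s<0$. Then every nonzero $U\in\NN_M(f)$ with $q\ge0$ is a positive traveling wave.
\end{cor}
\begin{proof}
We have $f(s)-s\ge c|s|$ on $[-\|U\|_\I,0]$ for some $c>0$. As for \eqref{kato}, the negative part of $U$ satisfies $(\Box+c)U_-\le0$. Testing with $e^{-\ga\LR X}$ gives $U\ge0$.

Let $D$ be a component of $\{U>0\}\subset\R^4$. Since $dU=0$ on $\p D$, the function $V=U1_D$ is a $C^{1,1}$ solution with $q\ge0$. The compact set $\{t=0,\ V\ge\de_1\}$ lies in one component $D'$ of $\{V\ge c'\}$, for some small regular value $c'<\de_1/2$. Applying \eqref{persist} in short time steps, we can join any point of $\{V\ge\de_1\}$ to that set within $\{V\ge\de_1/2\}$. Thus $\{V\ge\de_1\}\subset D'$.

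On $\p D'$ we have $dU\ne0$ and $q\ge0$, hence $\na U\ne0$. So $t$ is a proper submersion on $D'$ and on $\p D'$. By Ehresmann's theorem $D'$ is a product over $\R$, and its time slices are connected. Their diameters are then bounded, by the $L^2$ and Lipschitz bounds on $U$. By Proposition \ref{p:liou}, $V$ is a traveling wave. It is positive by the strong maximum principle, so $V=U$.
\end{proof}

\section{Global dynamics}\label{s:dyn}

In this section and the next, $f\in\mathcal R$ satisfies \eqref{focus}. The first lemma follows the arguments of Levine \cite{Lev} and Cazenave \cite{Caz}.

\begin{lem}\label{l:open}
The sets $\Sc$ and $\B$ are open, and forward global solutions are bounded in $\HH$ for $t\ge0$.
\end{lem}
\begin{proof}
For $\Sc$ this is the usual stability theory in $L^3_tL^6_x$. Put $y=\|u\|_2^2$, $z=\|\vec u\|_\HH^2$, $b=\nu-2-2c>0$ and $\vartheta=(\nu-2)/8$. Then $|z'|\lec z^2$, and by \eqref{focus},
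\begin{equation}\label{convex}
 y''\ge(\nu+2)\|u_t\|_2^2+b\|u\|_{H^1}^2-2\nu E\ge(1+\vartheta)\frac{y'^2}{y}+2\sqrt{\vartheta b}\,y'-2\nu E .
\end{equation}
Suppose that $\sqrt{\vartheta b}\,y'>\nu|E|$ at some time. Then this inequality persists, $y^{-\vartheta}$ is concave and decreasing, and $u$ blows up. Conversely, blow-up implies $\int z\,dt=\I$ over the lifespan, and so $y'\to\I$. Hence $\B$ is open.

For a global solution, $y'$ is thus bounded above. Since $y''\ge by-2\nu E$, we must have $y\le\max(y(0),2\nu E/b)$. Testing \eqref{convex} with a bump function bounds $\int_t^{t+1}z\,ds$, and Gronwall's inequality bounds $z$.
\end{proof}

Now let $u$ be forward global, with data in $\X$ and bounded by $M$. A bounded sequence in $\HH$ tends to zero in $|\cdot|_w$ if and only if all its translates tend weakly to zero \cite{Lio}. By Lemma \ref{l:conf} and \eqref{persist}, a nonzero limit solution satisfies $\|U(t)\|_\I\ge\de_0$ at every time, and so $\|U(t)\|_2\gec1$. Extracting weak limits one after another, we find along a subsequence of any $t_n\to\I$ that
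\begin{equation}\label{profile}
 \vec u(t_n)=\sum_{j=1}^N\vec U^j(0,\cdot-x^j_n)+r_n,\qquad|r_n|_w\to0,\qquad|x^i_n-x^j_n|\to\I\quad(i\ne j),
\end{equation}
where the $U^j$ are nonzero limit solutions and $0\le N\lec1$.

\begin{lem}\label{l:tw}
Every nonzero limit solution of $u$ is a traveling wave with a radial profile. In cases {\rm(A)} and {\rm(B)}, we have $N\le1$ in \eqref{profile}.
\end{lem}
\begin{proof}
Recall that a soliton of one sign is radial about some point \cite{GNN}. So case (C) follows from Corollary \ref{c:onesided}. In case (A), the radial Sobolev inequality shows that nonzero limits arise only from bounded $x_n$, and that they satisfy the hypothesis of Proposition \ref{p:liou}. They are stationary by symmetry.

Consider case (B). Suppose that $U^1$ in \eqref{profile} violates the diameter condition in Proposition \ref{p:liou}, along times $s_k$. Let $k=k(n)\to\I$ slowly. Then $u(t_n+s_{k(n)})$ has nonzero weak limits along $N+1$ mutually diverging sequences of translations: two from $U^1$, and one from each other $U^j$.

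Hence, for a sequence $t_n$ with maximal $N$, all $U^j$ are traveling waves. A traveling wave has $(E,P)=J(Q)(1-|\ell|^2)^{-1/2}(1,\ell)$. Energy and momentum decouple in \eqref{profile}, and the free energy of $r_n$ dominates its momentum. Therefore
\[
 Nm\le\sum_jJ(Q^j)\le\sqrt{E^2-|P|^2}<2m .
\]
So the maximal $N$ is at most one, and the argument applies to every nonzero limit solution. If its profile changed sign, both the positive and the negative part would be admissible in the definition of $m$, giving $J(Q)\ge2m$.
\end{proof}

Let $\W_M$ be the set of all $\vec Q_\ell$ with $Q$ a radial soliton and $\|\vec Q_\ell\|_\HH\le M$. It is compact, its elements decay exponentially with uniform bounds, and $|\ell|$ stays away from $1$ on it. We say that $\fy\in\HH$ is \emph{$\e$-close} to the configuration $(W_j,x_j)_{j\le N}$, where $W_j\in\W_M$, if
\[
 \Bigl|\fy-\sum_jW_j(\cdot-x_j)\Bigr|_w\le\e,\qquad|x_i-x_j|\ge1/\e\quad(i\ne j).
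\]
In case (A) we use only configurations with $\ell=x_j=0$.

\begin{proof}[Proof of \eqref{resol}]
By \eqref{profile} and Lemma \ref{l:tw}, $\vec u(t)$ is $\e(t)$-close to some configuration, with $\e(t)\to0$. Let $a(t)$ be the ordered list of the central values $Q(0)$ of its profiles. If $t_n\to\I$ and $|s_n-t_n|\le1$, the two sequences have the same limit solutions, up to translations. Hence the length $N$ of $a(t)$ is eventually constant, and $a(s_n)-a(t_n)\to0$. The set of limit points of $a(t)$ is therefore connected, and by Lemma \ref{l:rational} it is a single point. Since $Q(0)$ determines $Q$, we get \eqref{resol} with $N\ge0$.

If $N=0$, then $\|u(t)\|_4\to0$. The pair $(5/2,20/3)$ is Strichartz admissible for data in $\HH$ (see \cite{IMN}), and
\[
 \|f(u)\|_{L^1L^2}\lec\|u\|_{L^3L^6}^3\le\|u\|_{L^\I L^4}^{1/2}\|u\|_{L^{5/2}L^{20/3}}^{5/2}.
\]
A continuity argument on $[T,\I)$ shows that $u$ scatters. Thus $N\ge1$ on $\T$.
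\end{proof}

\section{Center-stable sets}\label{s:cs}

Fix $M$ and $\ka_0>0$. We call $\vec Q_\ell\in\W_M$ \emph{admissible} if $L_Q$ has no eigenvalue in $(-\ka_0^2,0)$. The admissible elements form a compact set. Nothing is assumed about the kernel, the positive eigenvalues or the threshold of $L_Q$. In this section norms are taken in $\HH$, and implicit constants depend only on $f$, $M$ and $\ka_0$.

\subsection{One soliton}
Let $W$ be the traveling wave with admissible data $\vec Q_\ell$, and consider
\begin{equation}\label{lin}
 (\Box+1)v=f'(W)v .
\end{equation}
Let $\ell$ point along the $x_1$ axis. The free energy of $v$ on the hyperplane $t=\sigma x_1$, $0\le\sigma\le|\ell|$, has a $\sigma$-derivative bounded by $\int|x_1f'(W)vv_t|\,dx$. Since $x_1f'(W)$ is bounded on these hyperplanes, all these energies are comparable. Hence $\|\vec v(t)\|$ is equivalent to the norm in the rest frame at the time $t\sqrt{1-|\ell|^2}$.

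In the rest frame the equation is $v_{tt}+L_Qv=0$. Let $\rho_i$ be orthonormal eigenfunctions for the negative eigenvalues $-k_i^2$. Their number is bounded, and $\ka_0\le k_i\lec1$. Let $v^u$ be the component of $v$ along the modes $e^{k_it}\rho_i$, and put $v^{cs}=v-v^u$. Orthogonally to the $\rho_i$ we have $L_Q\ge0$, so energy conservation allows at most linear growth there. We conclude that for some $\ka>0$ and all $s\ge0$,
\begin{equation}\label{dich}
\begin{gathered}
 \|\vec v(t)\|\simeq\|\vec v^u(t)\|+\|\vec v^{cs}(t)\|,\qquad\|\vec v^u(0)\|\simeq\sum_i|\Omega(v,\psi_i)|,\\
 \|\vec v^u(t+s)\|\gec e^{2\ka s}\|\vec v^u(t)\|,\qquad\|\vec v^{cs}(t+s)\|\lec\LR s\|\vec v^{cs}(t)\|,
\end{gathered}
\end{equation}
where $\psi_i$ is the Lorentz transform of $e^{-k_it}\rho_i$. For the free equation we set $v^u=0$.

\subsection{Difference estimate}
The next proposition says that the difference of two trapped solutions cannot begin to grow exponentially while it is small.

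\begin{prop}\label{p:cone}
For every large $L$ there are $\de,\e>0$ with the following property. Let $u,u'$ be solutions bounded by $M$ on $[0,\I)$. Suppose that at every time $t\ge T\ge L$, each of them is $\e$-close to some admissible configuration. Let $v=u'-u$. Then there is no $t_0\ge T$ such that
\begin{equation}\label{cone}
 0<\|\vec v(t_0)\|\le\de,\qquad\|\vec v(t_0)\|\ge e^{\ka L}\|\vec v(t_0-L)\| .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: decoupling.} Here $o(1)$ refers to $\e,\de\to0$ with $L$ fixed. Let $\|\vec v(t_0)\|\le\de$ and $I=[t_0-L,t_0+L]$, so that $\|\vec v\|\le C_L\|\vec v(t_0)\|$ on $I$. Let $W_1,\dots,W_N$ now denote the traveling waves issued from the configuration of $u$ at time $t_0$, with centers $x_j$ at that time.

By weak continuity of the flow, $u-\sum W_j$ is $o(1)$ in $L^\I(I;L^4)$. It is bounded in $L^{8/3}(I;L^8)$ by the Strichartz estimate, so it is $o(1)$ in $L^2(I;L^6)$. Therefore
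\[
 (\Box+1)v=Vv,\qquad\Bigl\|V-\sum_jf'(W_j)\Bigr\|_{L^1(I;L^3)}=o(1).
\]
Choose $\theta_0,\dots,\theta_N$ with $\sum\theta_j^2=1$ and derivatives $O(\e)$, such that for $j\ge1$, $\theta_j=1$ on $B(x_j,\frac1{8\e})$ and $\theta_j=0$ outside $B(x_j,\frac1{4\e})$. Let $v_j$ solve \eqref{lin} for $W_j$, with $W_0=0$ and data $\theta_j\vec v(t_0)$. The energy estimate gives, on $I$,
\[
 \|\theta_j\vec v-\vec v_j\|=o(1)\|\vec v(t_0)\|,\qquad\|\vec v\|^2=\sum_j\|\vec v_j\|^2+o(1)\|\vec v(t_0)\|^2 .
\]
Together with \eqref{dich}, this shows for any fixed $c>0$ and large $L$ that
\begin{equation}\label{grow}
 \max_j\|\vec v^u_j(t_0)\|\ge c\|\vec v(t_0)\|\quad\Longrightarrow\quad\|\vec v(t_0+L)\|\ge e^{\ka L}\|\vec v(t_0)\| .
\end{equation}

\emph{Step 2: iteration.} If \eqref{cone} holds, then \eqref{dich} gives $\|\vec v^{cs}_j(t_0)\|\lec(Le^{-\ka L}+o(1))\|\vec v(t_0)\|$ for all $j$. So the hypothesis of \eqref{grow} holds, with $c$ independent of $L$. We may thus replace $t_0$ by $t_0+L$ for as long as the norm stays below $\de$. After finitely many steps we reach a time $t_0$ and an index $j$ with
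\begin{equation}\label{exit}
 \|\vec v(t_0)\|\le\de,\qquad\|\vec v_j^u(t_0)\|\ge c_L\de .
\end{equation}

\emph{Step 3: comparison of traveling waves.} Fix a small $\de$, and suppose that \eqref{exit} occurs for arbitrarily small $\e$. Translate $(t_0,x_j)$ to the origin and pass to weak limits. Then $u$ tends to an admissible traveling wave $W$, and $u'$ tends to some $W'$, which is a traveling wave or zero. By \eqref{dich},
\[
 \|\vec W'(0)-\vec W(0)\|\le\de,\qquad\sum_i|\Omega(W'-W,\psi_i)(0)|\gec c_L\de .
\]
In particular $W'\ne0$. The velocities equal $P/E$, so they differ by $O(\de)$, and $\|\vec W'(t)-\vec W(t)\|\lec\de\LR t$. Hence $\Omega(W'-W,\psi_i)$ tends to zero as $t\to\I$. Its derivative is
\[
 \int[f(W')-f(W)-f'(W)(W'-W)]\psi_i\,dx=O(\de^2\LR t^2e^{-2\ka t})\qquad(t\ge0).
\]
Thus $c_L\de\lec\de^2$, which is false for small $\de$.
\end{proof}

\subsection{Proof of the theorems}
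Fix $L,\de,\e$ as above. Let $A=A(M,\ka_0,T,k)$ be the set of data in $\X$ whose solution is bounded by $M$ on $[0,\I)$ and is $\e$-close, at every $t\ge T$, to an admissible configuration of total index at least $k$. By \eqref{resol}, all trapped data of total index at least $k$ lie in these sets, with $M$, $1/\ka_0$ and $T\ge L$ integers.

Let $\vec u(0)\in A$, and take its configuration at time $T$. Let $\mathcal U$ be a $k$-dimensional space spanned by the data at time $T$ of growing modes of its solitons, chosen radial in case (A). Such a space exists, since the modes of different solitons are almost orthogonal for small $\e$.

Let $u'\ne u''$ have data in $A$ close to $\vec u(0)$, and put $v=u''-u'$. Step 1 above applies to $v$ at $t_0=T$, with the configuration of $u$. If $\vec v(T)$ made a sufficiently small angle with $\mathcal U$, then \eqref{grow} would give \eqref{cone} at time $T+L$. This contradicts Proposition \ref{p:cone}. So the states at time $T$ satisfy \eqref{graph}.

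Up to a small relative error, $\vec v(T)$ is the image of $\vec v(0)$ under the linearized flow along $u$, which is invertible. Hence \eqref{graph} holds in a neighborhood of $\vec u(0)$ in $A$, with the preimage of $\mathcal U$. Countably many such neighborhoods cover $A$. This proves Theorem \ref{thm2}.

Every trapped solution has total index at least one, so $\T$ has codimension at least one. By Baire's theorem it has no interior, and Lemma \ref{l:open} completes the proof of Theorem \ref{thm1}.\qed

\section{Level sets for generic nonlinearities}\label{s:level}

It remains to prove Proposition \ref{p:level}. The mechanism is that a source $\cos(\la U)$ emits waves wherever $dU$ is null, and this conflicts with \eqref{retadv}. The difficulty is that waves emitted at different points of one light ray may cancel. We compare the first and the last emitting point. The geometry forces the high frequency part of $U$ to agree at these two points, while the retarded and advanced formulas give it opposite signs.

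Let $\eta=\operatorname{diag}(-1,1,1,1)$. We use it to identify vectors with covectors, so that $q=\eta(dU,dU)$.

\subsection{A lacunary nonlinearity}
For an integer $M$, let $\mathcal E_M$ be the set of $f$ for which some $U\in\NN_M(f)$ has $q(0)\le-1/M$ and $1/M\le|U(0)|\le M$. By Lemmas \ref{l:limit} and \ref{l:reg}, it is closed in every $\F^k$. If $q<0$ somewhere, then this also happens at a point where $U\ne0$. So it suffices to show that $\mathcal E_M$ has no interior in $\F$.

Fix $f_*\in\F$, an integer $\al\ge10^4$, and $\Lambda=\{\frac1{2M}\le|s|\le2M\}$. For each closed interval $I\subset\Lambda$ with rational endpoints, fix a smooth $\chi_I\ge0$ which is positive exactly on the interior of $I$. Let the sequence $\chi_n$ contain each $\chi_I$ infinitely often, and put
\begin{equation}\label{lac}
 f=f_*+\sum_ng_n,\qquad g_n(s)=\la_n^{-\al}\chi_n(s)\cos(\la_ns),\qquad f_{<n}=f_*+\sum_{j<n}g_j .
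\end{equation}
We choose $\la_n$ inductively so that $\log\la_n\ge\la_{n-1}+\|\chi_n\|_{C^{2\al}}+\|f_{<n}\|_{C^{2\al}(\Lambda)}$. The series converges in $C^{\al-1}$, and it is as small as we wish if $\la_0$ is large.

\begin{prop}\label{p:rough}
Let $f$ be as in \eqref{lac} and $U\in\NN_M(f)$. Then $q\ge0$ wherever $U$ lies in the interior of $\Lambda$.
\end{prop}

This gives $f\notin\mathcal E_M$. By closedness in $\F^{\al-1}$, some smooth $f_{<n}$ also lies outside $\mathcal E_M$. Since $\al$ is arbitrary, Proposition \ref{p:level} follows.

We now fix $f$ and $U$ as in Proposition \ref{p:rough}. By Lemma \ref{l:reg}, $U$ is bounded in $C^{\al-3}$. Note that $\int f\chi_I\cos(\la_ns)\,ds\simeq\la_n^{-\al}$ for large $n$ with $\chi_n=\chi_I$. So $f$ is smooth on no subinterval of $\Lambda$, and the set $\{s\in\Lambda\mid f(s)=s\}$ has no interior.

\subsection{Smoothing estimate}
For a unit ball $B\subset\R^4$, put $\rho_B=\|U\|^2_{L^\I(2B)}$.

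\begin{lem}\label{l:smooth}
Let $s\ge0$. If $\|G\|_{H^s(B)}\le\rho_B$ for all $B$, then $\|K_\pm*G\|_{H^{s+0.992}(B)}\lec1$ for all $B$.
\end{lem}
\begin{proof}
We estimate on the ball at the origin, and decompose $G$ over a lattice of balls $B$. By interpolation, $\rho_B\lec\|U\|_{L^2(3B)}^{2(1-\vartheta)}$ with $\vartheta=2/(\al-1)$. Lemma \ref{l:flux}, \eqref{slab} and H\"older's inequality give
\begin{equation}\label{weights}
 \sum\rho_B\lec hT^{3\vartheta}\qquad(1\le h\lec T),
\end{equation}
where the sum is over the balls in $\{\LR X\simeq T,\ ||t|-r|\le h\}$.

Consider a dyadic space-time frequency $\la\ge1$. Where the spatial frequency is much smaller than $\la$, the operator is elliptic. It gains two derivatives there, with a rapidly decaying kernel. The remaining kernel is a mollification at scale $1/\la$ of
\[
 1_{\{\pm t>0\}}\,\frac cr\int_0^\I\sin(r\rho)\frac{\sin(t\LR\rho)}{\LR\rho}\,\phi(\rho/\la)\rho\,d\rho,
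\]
with a smooth cutoff $\phi$. For $||t|-r|\ge C(1+T/\la^2)$ the phase is nonstationary, and the kernel is $O(T^{-1}(\la||t|-r|)^{-j})$ for all $j$. By \eqref{weights}, these balls contribute $O(\la^{-s-1})$.

Each other ball contributes at most $C\la^{-s}\rho_B\min(\la^{-1},\la/T,\la^3T^{-3/2})$ in $L^2$. The three bounds come from the energy estimate, the formula above, and the dispersive estimate. We sum by \eqref{weights} with $h\simeq1+T/\la^2$, using the third bound for $T>\la^{10}$. The result is $O(\la^{-s-1+31\vartheta})$, and $31\vartheta<0.008$.
\end{proof}

Suppose that $U$ is bounded in $H^s(B)$ uniformly in $B$, for some $s\in[\al-3,\al+1]$. Then
\[
 \|f_{<n}(U)\|_{H^s(B)}\lec\rho_B\log\la_n,\qquad\|g_n(U)\|_{H^s(B)}\lec\rho_B\la_n^{s-\al}\log\la_n .
\]
The first bound follows from \eqref{meyer}, applied to a localization of $U$. For the second, $g_n(U)$ vanishes on $B$ unless $\rho_B\gec1$. In the chain rule of order $[s]$, all factors but one are $C^1$, and multiplication by $e^{i\la U}$ has norm $O(\la^{s-[s]})$ on $H^{s-[s]}$. These bounds are summable in $n$ if $s<\al$. Iterating Lemma \ref{l:smooth}, we find that $U$ is uniformly locally in $H^{\al+0.99}$.

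Fix a large ball $\mathbf B\subset\R^4$, a function $\zeta\in C_c^\I$ equal to $1$ on a much larger ball, and a small $c_0>0$. For $\la=\la_n$, let $1-\Pi$ be a smooth projection to space-time frequencies $\le c_0\la$. Define
\[
 w=\Pi U,\qquad V_\pm=K^0_\pm*(\zeta g_n(U)),\qquad R_\pm=w-\Pi V_\pm .
\]
Then for $0\le j\le6$, with norms taken on $\mathbf B$,
\begin{equation}\label{sizes}
\begin{aligned}
 \|w\|_{H^j}&\lec\la^{j-\al-0.99},&\qquad\|\Box w\|_{L^2}&\lec\la^{-\al+0.01},\\
 \|R_\pm\|_{H^j}&\lec\la^{j-\al-1.98},&\|\Box R_\pm\|_{H^j}&\lec\la^{j-\al-0.98}.
\end{aligned}
\end{equation}
The bounds on $w$, $\Box w$ and $\Box R_\pm$ follow from the regularity of $U$ and the equation. For $R_\pm$, we use \eqref{retadv} to write $U-V_\pm$ as the sum of four terms:
\begin{itemize}
\item $K_\pm*f_{<n}(U)$, which is $O(\log\la)$ in $H^{\al+1.982}$ by Lemma \ref{l:smooth};
\item $K_\pm*\sum_{j>n}g_j(U)$, which is $O(\la^{-\I})$ in $H^6$;
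\item $(K_\pm-K^0_\pm)*(\zeta g_n(U))$, which is $O(\log\la)$ in $H^{\al+2}$, since $K_\pm-K_\pm^0=-K^0_\pm*K_\pm$;
\item $K_\pm*((1-\zeta)g_n(U))$, which is bounded in every $C^j$ near $\mathbf B$. Indeed, by Lemma \ref{l:conf} it involves the kernel only for $r\le b'|t|$ with $b'<1$ and $|t|$ large, where all its derivatives are $O(|t|^{-3/2})$.
\end{itemize}

\subsection{Null points}
Suppose that Proposition \ref{p:rough} fails. Since $U$ is an open map on $\{q<0\}$, we can find a closed interval $I_0\subset\Lambda$ on which $f(s)\ne s$, and a regular value $c_*$ in its interior which is attained at a point where $q<0$. Let
\[
 \ZZ=\{X\mid q=0,\ dU\ne0,\ U\in I_0\}.
\]

At a point of $\ZZ$ where $dq=0$, the Hessian of $q$ does not vanish. To see this, regard the Hessian $H$ of $U$ as an $\eta$-symmetric operator. Then $dq=0$ means $H\,dU=0$. So the traces of $H$ and $H^2$ can be computed on $dU^\perp/\R\,dU$, which is a Euclidean plane. Using the equation, we get
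\begin{equation}\label{bochner}
 -\Box q=2\operatorname{tr}H^2\ge(\operatorname{tr}H)^2=(U-f(U))^2>0 .
\end{equation}

Put $\be=\al-10$. A \emph{sheet} is a $C^\be$ embedding $X:\OO\to\R^4$ of a ball $\OO\subset\R^3$, with image in $\ZZ$. We denote its conormal by $\mathbf n$. To \emph{shrink} $\OO$ is to replace it by some ball inside it.

\begin{lem}\label{l:sheets}
Let $\mathcal C\subset\ZZ$, and let $\pi$ be a $C^\be$ map from a neighborhood of $\mathcal C$ to $\R^3$ which restricts to a proper map $\mathcal C\to\OO$. After shrinking $\OO$, the part of $\mathcal C$ over $\OO$ is a finite disjoint union of sheets with $\pi\circ X={\rm id}$.
\end{lem}
\begin{proof}
Suppose first that $\mathcal C$ is locally contained in a hypersurface. By Sard's theorem, choose a common regular value of $\pi$ on finitely many pieces of hypersurface which cover $\mathcal C$ over a small ball. Near that value, $\mathcal C$ is contained in finitely many sections $X_i$ of $\pi$. The sets $\{X_i\in\mathcal C\}$ and $\{X_i=X_j\}$ are closed. Shrink $\OO$ until each of them is empty or all of $\OO$.

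By \eqref{bochner}, this applies to $\mathcal C\cap\{dq=0\}$. On the resulting sheets $q$ vanishes to exactly second order, so they are open in $\ZZ$. The rest of $\mathcal C$ is therefore proper over $\OO$, and it lies in the hypersurface $\{q=0,\ dq\ne0\}$.
\end{proof}

We next find a sheet on which $dq$ and $dU$ are independent. Let $\Sigma$ be a component of $\{U=c_*\}$ containing a point where $q<0$. By Lemma \ref{l:conf}, $x_1-b'\LR t$ has a maximum on $\Sigma$ for some $b'<1$, and $q>0$ there. Join the two points by an arc in $\Sigma$, and thicken it to a three-parameter family of arcs in level sets of $U$. Apply Lemma \ref{l:sheets} to the projection along these arcs. Then $q$ changes sign across one of the sheets, so $dq\ne0$ somewhere on it. As the arcs are transverse to the sheet, $dq$ and $dU$ are independent there.

Call this piece $X_0$, and put
\[
 c(z)=U(X_0(z)),\qquad\xi(z)=dU(X_0(z))\qquad(z\in\OO).
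\]
Then $dc\ne0$.

Given a sheet $X$ and null covectors $p(z)$, a \emph{$p$-contact} is a point $Y\in\ZZ$ on the ray $X(z)+\R p(z)$ with $dU(Y)=p(z)$. Suppose that the map from $z$ to the pair (ray, covector) is an immersion. Then, after shrinking, a left inverse expresses $z$ as a $C^\be$ function of the contact $Y$. This map is proper by Lemma \ref{l:conf}, so Lemma \ref{l:sheets} arranges the contacts in finitely many sheets. If $p\cdot dX=\pm dc$, then $d(U\circ Y)=\pm dc$ on each of them, because $\eta(p,p)=\eta(p,dp)=0$.

This applies to $(X_0,\xi)$: a vector in the kernel would be parallel to $\xi$ and annihilated by $H$, whereas $2H\xi=dq\ne0$. Among the sheets of $\xi$-contacts on which $U=c(z)$, let $X_+$ be the earliest along the rays and $X_-$ the latest. They may coincide.

We shrink $\OO$ so that on each sheet we use, each of $dq$, $\eta(\mathbf n,\mathbf n)$ and $\eta(\mathbf n,dU)$ vanishes either identically or nowhere. The last two cannot both vanish, since $dc\ne0$. On $X=X_\pm$, the null covectors $p$ with $p\cdot dX=dc$ are $\xi$ and, if neither of these two vanishes, the reflected covector
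\[
 \bar\xi=\xi-2\frac{\eta(\mathbf n,\xi)}{\eta(\mathbf n,\mathbf n)}\,\mathbf n .
\]
Its rays are transverse to $X$, and $\eta(\xi,\bar\xi)\ne0$. So the contacts for $-\xi$ and $\pm\bar\xi$ also form finitely many sheets.

Choose $z_0$ with $U(Y(z_0))\ne c(z_0)$ for all contact sheets with $U\circ Y\not\equiv c$. Then choose a short rational interval $I\subset I_0$ around $c(z_0)$, and shrink $\OO$ around $z_0$. We obtain $\chi_I(c)>0$ on $\OO$, and the following holds for the contacts with $U\in I$:
\begin{enumerate}
\item[(a)] there is no $\xi$-contact before $X_+$ or after $X_-$;
\item[(b)] neither of $X_\pm$ has a contact for $-\xi$ or $-\bar\xi$;
\item[(c)] each of $X_\pm$ has either no $\bar\xi$-contact, or a sheet $Y$ of them with $U\circ Y=c$.
\end{enumerate}
From now on $\la=\la_n\to\I$ along the indices with $\chi_n=\chi_I$, and $\mathbf B$ contains all the sheets.

\subsection{Traces}
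For a sheet $X$ with $U\circ X=c$, and for $a\in C_c^\be(\OO)$, define
\[
 \Tr_X(v;a)=\int v(X(z))e^{-i\la c(z)}a(z)\,dz .
\]
We also write $Dv=\eta(\xi(z),dv)$ for the derivative along the rays. The next bound improves on the loss $\la^{1/2}$ of the usual trace inequality.

\begin{lem}\label{l:trace}
With norms taken on $\mathbf B$,
\[
 |\Tr_X(v;a)|\lec\la^{1/3}\|v\|_2+\la^{-1}\bigl(\|\Box v\|_2+\|v\|_{H^1}\bigr).
\]
\end{lem}
\begin{proof}
Use coordinates $(z,y)$ in which the sheet is $\{y=0\}$, and absorb the Jacobian in $a$. Put $n_0=\eta(dy,dy)$ and $n_1=\eta(dy,dU)$ at $y=0$. We have
\[
 -e^{i\la U}\Box(e^{-i\la U}B)=-\Box B-2i\la\eta(dU,dB)+i\la(\Box U)B-\la^2qB,
\]
where $q=O(y)$. The main part of this operator is $n_0\p_y^2-2i\la n_1\p_y$. Let $\theta$ be a cutoff equal to $1$ near $0$, and set
\[
 B=\frac{a\,\theta(\la^{2/3}y)}{n_0}\int_0^{y_+}e^{2i\la n_1s/n_0}ds\quad\text{if }n_0\ne0,\qquad
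 B=\frac{a\,\theta(\la^{2/3}y)1_{\{y>0\}}}{-2i\la n_1}\quad\text{if }n_0\equiv0 .
\]
In both cases $\|B\|_2\lec\la^{-1}$.

In the first case, for $y>0$, the functions $B$, $\p_zB$, $\p_z^2B$, $\p_yB$, $\p_y\p_zB$, $\p_y^2B$ are of order $\la^{-2/3}$, $\la^{-1/3}$, $1$, $1$, $\la^{1/3}$, $\la$ respectively. Also $\la n_1\int_0^ye^{2i\la n_1s/n_0}ds=O(1)$. In the second case the coefficient of $\p_y^2$ is $O(y)$. So in both cases the operator maps $B$ to $(a+O(\la^{-1}))\de(y)$, plus a function of size $O(\la^{2/3})$ supported in $|y|\lec\la^{-2/3}$. Pairing with $e^{-i\la U}v$ proves the lemma.
\end{proof}

By \eqref{sizes} we therefore have, on each of our sheets,
\begin{equation}\label{traces}
 |\Tr(w;a)|+|\Tr(DR_\pm;a)|\lec\la^{-\al-0.6},\qquad|\Tr(R_\pm;a)|\lec\la^{-\al-1.6}.
\end{equation}
The next lemma linearizes the contact relations at frequency $\la$, in the spirit of Bony's paralinearization \cite{Bony}. We call a quantity \emph{negligible} if it is $O(\la^{-\al-2})$.

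\begin{lem}\label{l:para}
Let $c_0$ be small and $a\in C_c^\be(\OO)$.
\begin{enumerate}
\item[(i)] $\Tr_{X_\pm}((1-\Pi)V_\pm;a)$ and $\Tr_{X_\pm}(D(1-\Pi)V_\pm;a)$ are negligible.
\item[(ii)] $\Tr_{X_+}(w;a)-\Tr_{X_-}(w;a)$ is negligible.
\item[(iii)] If $X=X_\pm$ has a sheet $Y$ as in {\rm(c)}, then $|\Tr_X(Dw;a)|\lec\la^{-\al-0.6}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let a tilde denote the smoothing of a function of $z$ to frequencies $\lec\la^{3/4}$, after a fixed cutoff. It changes a $C^\be$ function by $O(\la^{-3\be/4})$. Define $\tilde\Tr$ with $\tilde X,\tilde c,\tilde a$ in place of $X,c,a$, and with a fixed smooth cutoff equal to $1$ near the support of $a$.

We use two facts. If $\|v\|_{C^1}\lec\la^{6-\al}$, then $\Tr(v)-\tilde\Tr(v)$ is negligible. If $v$ is bounded and has frequencies $O(c_0\la)$, then $\tilde\Tr(v)=O(\la^{-\I})$ by nonstationary phase, since $dc\ne0$. Together they give (i).

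Now let $X$ and $Y$ be disjoint sheets with $U\circ X=U\circ Y=c$ and $dU(X)=\xi$. Suppose that $X-Y$ is null and
\[
 dU(Y)=dU(X)+\nu\,dq(X)=\sigma(X-Y)
\]
for some functions $\nu(z)$, $\sigma(z)$. Then
\[
 \Psi=U(X)+\nu q(X)-U(Y)-\tfrac\sigma2\,\eta(X-Y,X-Y),
\]
regarded as a function of independent variables $(X,Y,\nu,\sigma)$, vanishes with its gradient at the given values. Hence $\Psi(\tilde X,\tilde Y,\tilde\nu,\tilde\sigma)=O(\la^{-3\be/2})$, which is negligible. Insert
\[
 U=(1-\Pi)U+w,\qquad q=\eta\bigl(d(1-\Pi)U,d(1-\Pi)U\bigr)+2\eta(dU,dw)-\eta(dw,dw),
\]
and integrate against $e^{-i\la\tilde c}\tilde a$. The terms without $w$ are $O(\la^{-\I})$, and the term quadratic in $w$ is negligible. We conclude that
\begin{equation}\label{match}
 \Tr_X(w;a)-\Tr_Y(w;a)+2\Tr_X(Dw;\nu a)\quad\text{is negligible.}
\end{equation}
With $\nu=0$ this is (ii).

In (iii), if $dq\ne0$ on $X$, then $\bar\xi=\xi+\nu\,dq$ with $\nu\ne0$, and we apply \eqref{match} and \eqref{traces}. If $dq\equiv0$ on $X$, the same argument with $\Psi=q(X)$ shows that $\Tr_X(Dw;a)$ is negligible.
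\end{proof}

\subsection{First and last contact}
We now compute $\Tr_X(w;a)$ for $X=X_+$ from the retarded formula. Put $\ga(z)=1/\eta(\xi,\bar\xi)$ if $X$ has a sheet as in (c), and $\ga=0$ otherwise. By \eqref{traces} and Lemma \ref{l:para}\,(i),\,(iii),
\begin{equation}\label{reduce}
 \Tr_X(w;a)=\Tr_X(V_+;a)-\frac1{i\la}\Tr_X(DV_+;\ga a)+O(\la^{-\al-1.6}).
\end{equation}
The second term is inserted to remove the waves which arrive along the reflected rays. Let $Y=X(z)-r(1,\om)$ with $\om\in S^2$. By Kirchhoff's formula, the first two terms on the right equal
\begin{equation}\label{osc}
 \frac{\la^{-\al}}{8\pi}\sum_\pm\iiint e^{i\la(\pm U(Y)-c(z))}\bigl(A_\pm+\la^{-1}A'_\pm\bigr)a(z)\,r\,d\om\,dr\,dz,
\end{equation}
where $A_\pm=\zeta(Y)\chi_I(U(Y))\bigl[1\mp\ga\,\eta(\xi,dU(Y))\bigr]$, and $A_\pm'$ is a fixed amplitude with the same support property.

\emph{Away from the vertex.} Consider a critical point of the phase with $r>0$. The derivatives in $(r,\om)$ show that $dU(Y)$ is parallel to $X-Y$. The derivatives in $z$ show that $\pm dU(Y)\cdot dX=dc$. Thus $Y$ is a contact in the past of $X$. By (a) and (b), the sign is $+$ and $dU(Y)=\bar\xi$. Near such a point we gain two powers of $\la$, as follows.

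First, regard the six critical point equations as equations for $(p,\om)$, where $p=dU(Y)$. Their solution $p=\bar\xi(z)$ is nondegenerate. Indeed, a variation of $p$ in the kernel is both parallel to $\mathbf n$ and orthogonal to $\bar\xi$, and $\eta(\mathbf n,\bar\xi)\ne0$. Hence
\[
 1-\ga\,\eta(\xi,dU(Y))=\ga\,\eta(\xi,\bar\xi-dU(Y))
\]
is a linear combination of derivatives of the phase, with regular coefficients. One integration by parts gains $\la^{-1}$.

Secondly, the Hessian of the phase has rank at least two. To see this, view the phase as $U(Y)-U(X)$ on the manifold of null separated pairs with $X$ on the sheet. Its mixed Hessian is a nonzero multiple of $\eta(\de X,\de Y)$, for $\de X,\de Y$ orthogonal to $X-Y$ and $\de X$ tangent to the sheet. As the ray is transverse to the sheet, these $\de X$ fill a spacelike plane. Stationary phase in two variables gains another $\la^{-1}$.

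So for each $r_0>0$, the smoothly truncated region $r\gec r_0$ contributes a negligible amount to \eqref{osc}.

\emph{Near the vertex.} For small $r$, the term with the sign $-$ is nonstationary in $z$. For the sign $+$, fix $z$ and write $\xi=\xi_0(dt-\om_0\cdot dx)$. Then
\[
 U(Y)-c=-r\xi_0(1-\om\cdot\om_0)+O(r^2).
\]
We apply stationary phase in $\om$, with the parameter $\la r$. There are two nondegenerate critical points. The one near $-\om_0$ has a phase which is nonstationary in $r$, and contributes $O(\la^{-2})$. Let $Y_r$ correspond to the one near $\om_0$, and put $h(r)=U(Y_r)-c$. The integral in $(r,\om)$ becomes
\begin{equation}\label{vertex}
 \frac{2\pi}{i\la\xi_0}\int_0^\I e^{i\la h(r)}b(r)\,dr+O(\la^{-2}\log\la),\qquad b(0)=\chi_I(c),
\end{equation}
with a regular amplitude $b$ supported near $r=0$.

We claim that $h$ vanishes at $r=0$ to order $j=2$ or $j=3$, with $j$ independent of $z$. Let $\mathbf l=(1,-\operatorname{sign}(\xi_0)\na U/|\na U|)$. On $\ZZ$ it is the vector corresponding to $-dU/U_t$. We have $Y_r=X-r\,\mathbf l(Y_r)$, and $h'(r)$ is a nonvanishing multiple of $q(Y_r)$. There are three cases.
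\begin{itemize}
\item If $dq\ne0$ and $\mathbf l$ is transverse to the sheet, then $j=2$.
\item Let $dq\ne0$ and $\mathbf l$ be tangent to the sheet. Then $\mathbf l(\mathbf lq)=0$ there, and $\p_r^2Y_r=2\na_{\mathbf l}\mathbf l$ at $r=0$. Since $2H\xi=dq$, we get
\[
 \p_r^2q(Y_r)\big|_{r=0}=dq(\na_{\mathbf l}\mathbf l)=\eta(dq,dq)/(2\xi_0^2).
\]
This is nonzero, because $\eta(\mathbf n,\xi)=0$ forces $\eta(\mathbf n,\mathbf n)\ne0$. So $j=3$.
\item Let $dq\equiv0$. Then $H\xi=0$. Since $z\mapsto(\text{ray},\xi)$ is an immersion, $\mathbf l$ is transverse to the sheet, and \eqref{bochner} gives $j=3$.
\end{itemize}
If $h(r)=h_jr^j+O(r^{j+1})$, the integral in \eqref{vertex} equals
\[
 \chi_I(c)\,\Gamma(1+1/j)\,(\la|h_j|)^{-1/j}\bigl(e^{\pm i\pi/(2j)}+o(1)\bigr),
\]
uniformly on compact subsets of $\OO$. Its real part is positive and $\gec\la^{-1/2}$.

Take $a=\xi_0a_0$, where $a_0\in C_c^\I(\OO)$ is nonnegative and not identically zero. From \eqref{reduce}--\eqref{vertex} we obtain, for large $\la$,
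\[
 \operatorname{Re}\,i\Tr_{X_+}(w;a)\gec\la^{-\al-3/2}.
\]
On the last sheet $X_-$ we argue in the same way with $V_-$. Now $Y=X(z)+r(1,\om)$, and the factor in front of the integral in \eqref{vertex} changes sign. Since $\xi_0$ is the same on both sheets,
\[
 -\operatorname{Re}\,i\Tr_{X_-}(w;a)\gec\la^{-\al-3/2}.
\]
These two inequalities contradict Lemma \ref{l:para}\,(ii). This proves Proposition \ref{p:rough}, and with it Proposition \ref{p:level}.\qed

\begin{thebibliography}{99}

\bibitem{BJ} P.~Bates, C.~Jones, \emph{Invariant manifolds for semilinear partial differential equations}, Dynamics Reported \textbf{2} (1989), 1--38.

\bibitem{BMW} B.~Birnir, H.~McKean, A.~Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. \textbf{47} (1994), 1043--1051.

\bibitem{Bony} J.-M.~Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{14} (1981), 209--246.

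\bibitem{BRS} N.~Burq, G.~Raugel, W.~Schlag, \emph{Long time dynamics for damped Klein-Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 1447--1498.

\bibitem{Caz} T.~Cazenave, \emph{Uniform estimates for solutions of nonlinear Klein-Gordon equations}, J. Funct. Anal. \textbf{60} (1985), 36--55.

\bibitem{CJ} G.~Chen, J.~Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein-Gordon equations}, arXiv:2301.10279.

\bibitem{CMY} R.~C\^ote, Y.~Martel, X.~Yuan, \emph{Long-time asymptotics of the one-dimensional damped nonlinear Klein-Gordon equation}, arXiv:2002.01826.

\bibitem{CM} R.~C\^ote, C.~Mu\~noz, \emph{Multi-solitons for nonlinear Klein-Gordon equations}, Forum Math. Sigma \textbf{2} (2014).

\bibitem{DS} R.~Donninger, W.~Schlag, \emph{Numerical study of the blowup/global existence dichotomy for the focusing cubic nonlinear Klein-Gordon equation}, Nonlinearity \textbf{24} (2011), 2547--2562.

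\bibitem{DJKM} T.~Duyckaerts, H.~Jia, C.~Kenig, F.~Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. \textbf{27} (2017), 798--862.

\bibitem{DKM} T.~Duyckaerts, C.~Kenig, F.~Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. \textbf{1} (2013), 75--144.

\bibitem{FH} R.~Froese, I.~Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.

\bibitem{GNN} B.~Gidas, W.-M.~Ni, L.~Nirenberg, \emph{Symmetry of positive solutions of nonlinear elliptic equations in $\R^n$}, Adv. Math. Suppl. Stud. \textbf{7A} (1981), 369--402.

\bibitem{GK} J.~G\'omez, J.~Krieger, \emph{Effective threshold dynamics for the cubic nonlinear Klein-Gordon equation in three dimensions}, arXiv:2610.41718.

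\bibitem{GGSZ} O.~Gomide, M.~Guardia, T.~Seara, C.~Zeng, \emph{On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting}, arXiv:2107.14566.

\bibitem{IMN} S.~Ibrahim, N.~Masmoudi, K.~Nakanishi, \emph{Scattering threshold for the focusing nonlinear Klein-Gordon equation}, Anal. PDE \textbf{4} (2011), 405--460.

\bibitem{JLSX} H.~Jia, B.~Liu, W.~Schlag, G.~Xu, \emph{Generic and non-generic behavior of solutions to defocusing energy critical wave equation with potential in the radial case}, Int. Math. Res. Not. (2017), 5977--6035.

\bibitem{Jor} K.~J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. \textbf{77} (1961), 295--308.

\bibitem{Kom} A.~Komech, \emph{Attractors of nonlinear Hamiltonian PDEs}, arXiv:1409.2009.

\bibitem{Lev} H.~Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. \textbf{192} (1974), 1--21.

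\bibitem{Lio} P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984), 223--283.

\bibitem{Mey} Y.~Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M. Bony}, Rend. Circ. Mat. Palermo (2), suppl. 1 (1981), 1--20.

\bibitem{NS1} K.~Nakanishi, W.~Schlag, \emph{Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation}, J. Differential Equations \textbf{250} (2011), 2299--2333.

\bibitem{NS2} K.~Nakanishi, W.~Schlag, \emph{Global dynamics above the ground state for the nonlinear Klein-Gordon equation without a radial assumption}, Arch. Ration. Mech. Anal. \textbf{203} (2012), 809--851.

\bibitem{PS} L.~Payne, D.~Sattinger, \emph{Saddle points and instability of nonlinear hyperbolic equations}, Israel J. Math. \textbf{22} (1975), 273--303.

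\bibitem{Tao1} T.~Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, arXiv:math/0309428.

\bibitem{Tao2} T.~Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, arXiv:math/0611402.

\end{thebibliography}

\end{document}
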